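\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dv}{\operatorname{div}}

\title{Logarithmic derivatives of hypoelliptic heat kernels\\ via pinned diffusion processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

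\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that the Riemannian bounds on logarithmic derivatives of the heat kernel hold on every compact sub-Riemannian manifold and every nilpotent Lie group, with no condition on the step or on abnormal geodesics. In the same generality we prove the Li-Yau inequality with any constant $\alpha>1$, the gradient bound $|\nabla P_tf|\le CP_t|\nabla f|$, and the logarithmic Sobolev inequality for the heat kernel measure. For symmetric diffusions the last inequality follows from two-sided Gaussian bounds alone. There are two tools: a change in the duration of one short piece of a pinned diffusion, and Hausdorff's moment inequalities.
\end{abstract}

\section{Introduction}

Let $M$ be a connected smooth manifold, let $w$ be a $d$-dimensional Brownian motion, and let $X$ solve the Stratonovich stochastic differential equation
\begin{equation}\label{sde}
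dX_t=\sum_{i=1}^d V_i(X_t)\circ dw^i_t+V_0(X_t)\,dt,\qquad X_0=a\in M .
\end{equation}
We assume that the smooth vector fields $V_1,\dots,V_d$ are bracket generating at every point, and that $V_0=\sum_{i=1}^d c_iV_i$ with smooth functions $c_i$. We write $p_t(x,y)$ for the heat kernel, $P_t$ for the semigroup, $\rho$ for the Carnot-Carath\'eodory distance, and $\nabla f=(V_1f,\dots,V_df)$. The main cases are compact manifolds, and nilpotent Lie groups with left-invariant $V_i$ and $V_0=0$.

Conditioning on $X_T=b$ produces the pinned diffusion measure $\Q^T_{a,b}$. Its support was determined by Inahama \cite{ina} on Euclidean space, for a wider class of vector fields. It is the closure of the skeleton paths that end at $b$ and whose controls are regular points of the end point map. This tells us where the pinned process can go. How it gets there is governed by its drift $\nabla\log p_{T-t}(\cdot,b)$, and analysis on Riemannian loop spaces starts from bounds on this vector field.

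Let us recall the situation on a compact Riemannian manifold. There one has
\begin{equation}\label{i.log}
|V_{i_1}\cdots V_{i_k}\log p_t(\cdot,y)|(x)\le C_k\Bigl(\frac{\rho(x,y)}{t}+\frac1{\sqrt t}\Bigr)^k ;
\end{equation}
see \cite{bis,sheu,st,hsu}. Three other estimates accompany this one. The first is the inequality of Li and Yau \cite{ly} for positive solutions $u$ of the heat equation,
\begin{equation}\label{i.ly}
\frac12|\nabla\log u|^2\le\alpha\,\partial_t\log u+\frac Ct .
\end{equation}
The other two are the gradient bound and the logarithmic Sobolev inequality of Bakry-\'Emery theory \cite{bgl}:
\begin{gather}
|\nabla P_tf|\le C\,P_t|\nabla f|,\label{i.be}\\
P_t(f^2\log f^2)-P_t(f^2)\log P_t(f^2)\le Ct\,P_t(|\nabla f|^2).\label{i.lsi}
\end{gather}
The usual proofs rely on ellipticity and on curvature bounds. Are these estimates still true under H\"ormander's condition?

Many special cases have been settled. Neel and Sacchelli \cite{ns} estimated logarithmic derivatives away from abnormal minimizing geodesics. Cao and Yau \cite{cy} proved an inequality of type \eqref{i.ly} in step two, which X.-M.~Li \cite{xml} applied to hypoelliptic bridges. Bakry-Baudoin-Bonnefont-Qian \cite{bbbq} and Baudoin-Garofalo \cite{bg} obtained \eqref{i.ly} from generalized curvature-dimension conditions, again in step two.

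The weaker form $|\nabla P_tf|^q\le C_qP_t(|\nabla f|^q)$ of \eqref{i.be}, with $q>1$, is due to Driver and Melcher \cite{dm} on the Heisenberg group and to Melcher \cite{mel} on Lie groups. It does not yield \eqref{i.lsi}. H.-Q.~Li \cite{hql} proved \eqref{i.be} on the Heisenberg group; see also \cite{bbbc,hz}. His result was extended to H-type groups \cite{eld,hl} and to some further groups of step two \cite{zh}. These proofs use explicit formulas for the kernel. In a general metric setting, Coulhon-Jiang-Koskela-Sikora \cite{cjks} characterized the variant $|\nabla P_tf|^2\le CP_{ct}(|\nabla f|^2)$, in which the two times differ.

As far as we know, \eqref{i.log}--\eqref{i.lsi} have remained open for general H\"ormander systems, and even for general Carnot groups. The singular controls that complicate the support theorem are an obstacle here too, and they need not be rare \cite{lrt}. Curvature conditions of measure contraction type can fail already in step two \cite{rz}.

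We prove that all four estimates hold, for all $t>0$ and at all points, on every compact manifold and every connected nilpotent Lie group (Theorems \ref{th.log}, \ref{th.ly} and \ref{th.be}). In \eqref{i.ly} any $\alpha>1$ is allowed, and there is a matrix version. For symmetric generators we also find the best leading constants (Theorem \ref{th.sharp}). In particular, the Varadhan-L\'eandre formula $2t\log p_t\to-\rho^2$ can be differentiated in $t$ at every pair of points.

The first order estimates, with some constant $\alpha$, hold on every Lie group of polynomial growth as well. The logarithmic Sobolev inequality needs even less. It holds for every symmetric diffusion with volume doubling and two-sided Gaussian bounds (Theorem \ref{th.lsi}).

Our input is the classical Gaussian bounds for $p_t$ and its derivatives. The upper and lower bounds have different constants in the exponent, so dividing one by the other leaves an error $e^{C\rho^2/t}$. We remove this error by means of the inequality
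\begin{equation}\label{i.back}
p_{t+h}(x,y)\le C\exp\Bigl(\frac{Ch\rho(x,y)^2}{t^2}\Bigr)p_t(x,y),\qquad t,h>0,
\end{equation}
which runs in the direction opposite to the parabolic Harnack inequality. To prove it we cut the pinned diffusion into about $\rho^2/t$ pieces. An average piece moves only a diffusive distance, and on such a piece the mismatch of the constants costs a bounded factor. We then shorten one piece. Lengthening a piece instead shows that $p_t$ really does grow at rate $\rho^2/t^2$. A moment inequality turns this into a pointwise lower bound on $\partial_t\log p_t$, which is the key to \eqref{i.ly}--\eqref{i.lsi}.

Several of these ideas have ancestors. Inserting or deleting a short piece of path is reminiscent of ratio limit theorems for Markov chains \cite{ko}. Our use of moments is a finite version of the argument by which minimal positive solutions are shown to be exponentials \cite{mar,kt,kpp}. The passage from weighted estimates to \eqref{i.be} and \eqref{i.lsi} follows the pattern of \cite{bbbc,hz}.

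The paper is arranged as follows. Section \ref{s.heat} fixes the hypotheses and recalls the known heat kernel bounds. Section \ref{s.nil} contains the lifting theorem, the moment inequality and a Liouville-type lemma. Section \ref{s.time} is the heart of the paper and studies the dependence of $p_t$ on $t$. The main theorems are stated and proved in Sections \ref{s.log} and \ref{s.fun}.

\medskip
\noindent{\bf Notation:} The letters $C$ and $c$ denote positive constants which may change from line to line. They never depend on times, points or test functions.
\begin{itemize}
\item $B(x,r)$ is the open $\rho$-ball and $v(x,r)$ is its volume for the reference measure $m$. The average of $f$ over a ball $B$ is $f_B$. When $x$ and $y$ are understood we write $\rho=\rho(x,y)$, $p_t=p_t(x,y)$ and
\[
\omega=\omega_t(x,y):=\frac{\rho(x,y)}t+\frac1{\sqrt t}.
\]
\item For a word $I=(i_1,\dots,i_k)$ in $\{1,\dots,d\}$ we set $|I|=k$ and $V_I=V_{i_1}\cdots V_{i_k}$. Superscripts, as in $V_I^x$ and $V_I^y$, show on which variable the operator acts. For $\xi\in\R^d$ we set $V_\xi=\sum_i\xi_iV_i$.
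\item ``Lipschitz'' refers to $\rho$. The space $\cD$ consists of the smooth functions $f$ on $M$ for which $f$ and $\nabla f$ are bounded.
\item For a probability measure $\mu$ and $g\ge0$, $\Ent_\mu(g)=\int g\log g\,d\mu-\int g\,d\mu\,\log\int g\,d\mu$.
\end{itemize}

\section{Preliminaries from heat kernel theory}\label{s.heat}

Let $m$ be a smooth positive measure on $M$. The operator $\Delta=\sum_{i=1}^d\{V_i^2+(\dv_mV_i)V_i\}$ is symmetric with respect to $m$, and the generator of \eqref{sde} is
\[
\cA=\frac12\sum_{i=1}^dV_i^2+V_0=\frac12\Delta+W,
\]
where $W$ is a smooth linear combination of $V_1,\dots,V_d$. We always assume that closed balls are compact, that $X$ does not explode, and that one of the following holds:
\begin{center}
$W=0$; \qquad or \qquad $M$ is compact and $m$ is the invariant probability measure.
\end{center}
In both cases $\dv_mW=0$. The heat kernel is the transition density with respect to $m$. It is smooth by H\"ormander's theorem.

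\subsection{The hypotheses}

In the following conditions $A\ge2$ and $A_k\ge2$ are constants. The inequalities are required for all $x,y\in M$ and all $r,t>0$.
\begin{enumerate}
\item[(D)] $v(x,2r)\le A\,v(x,r)$.
\item[(G)] $\displaystyle p_t(x,y)\ge\frac{e^{-A\rho^2/t}}{A\,v(x,\sqrt t)}$, \ and \ $\displaystyle t^j|\partial_t^jp_t(x,y)|\le\frac{A\,e^{-\rho^2/(At)}}{v(x,\sqrt t)}$ for $j=0,1,2$.
\item[(R$_k$)] $\displaystyle t^{|I|/2}\bigl(|V_I^xp_t(x,y)|+|V_I^yp_t(x,y)|\bigr)\le\frac{A_k\,e^{-\rho^2/(A_kt)}}{v(x,\sqrt t)}$ for $1\le|I|\le k$.
\item[(P)] $\displaystyle\int_{B(x,r)}|f-f_{B(x,r)}|\,dm\le Ar\int_{B(x,Ar)}|\nabla f|\,dm$ for smooth $f$.
\end{enumerate}
Conditions (D) and (G) are in force from now on. The Gaussian bounds justify the differentiations under the integral sign made below. We shall use three facts.

\begin{enumerate}
\item[{\bf (a)}] For every $L\ge2$, (D) and the lower bound in (G) give a constant $C$ with
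\begin{equation}\label{dom}
v(x,\sqrt t)^{-1}e^{-\rho(x,y)^2/(Lt)}\le C\,p_{ALt}(x,y).
\end{equation}

\item[{\bf (b)}] If $\phi$ is Lipschitz, its distributional derivatives $V_i\phi$ are bounded functions, and $|\nabla\phi|$ is at most the Lipschitz constant almost everywhere \cite{gn}. If $\phi$ also has compact support, the forward equation gives
\begin{equation}\label{weak}
\int\phi\,\partial_tp_t(x,\cdot)\,dm=\int\Bigl\{-\frac12\nabla\phi\cdot\nabla p_t(x,\cdot)+(W\phi)\,p_t(x,\cdot)\Bigr\}dm .
\end{equation}

\item[{\bf (c)}] Let $W=0$. Then the bounds for $j=1,2$ in (G) follow, with a larger $A$, from (D) and the two-sided bound on $p_t$. Moreover, there are $C$ and $q>2$, depending only on $A$, such that for every ball $B=B(x,r)$
\begin{align}
\int_B|f-f_B|^2dm&\le Cr^2\int_{B(x,2r)}|\nabla f|^2dm,\label{poin}\\
\Bigl(\frac1{m(B)}\int|g|^qdm\Bigr)^{2/q}&\le\frac C{m(B)}\int(r^2|\nabla g|^2+g^2)\,dm .\label{sob}
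\end{align}
Here $f$ is smooth, and $g$ is Lipschitz with support in $B$. Finally, for every $\eta>0$,
\begin{equation}\label{sharpup}
p_t(x,y)\le C_\eta\,v(x,\sqrt t)^{-1}e^{-(1-\eta)\rho^2/(2t)}.
\end{equation}
For these results see \cite{sc95,stu}.
\end{enumerate}

\subsection{Where the hypotheses hold}

\begin{example}[Compact manifolds]\label{ex.cpt}
Let $M$ be compact. Then (D), (G), (P) and all the (R$_k$) hold.

Indeed, (D) is proved in \cite{nsw} and (P) in \cite{jer}. For $t\le1$, the Gaussian bounds for $p_t$ and for its derivatives in $t$ and $x$ are proved in \cite{js}; see also \cite{ks3}. They hold relative to any smooth positive measure. In particular the kernel at time $1$ is bounded below. By Doeblin's theorem there is a unique invariant probability measure $m$. It has a smooth positive density, and relative to $m$ the quantity $\sup|p_t-1|$ decays exponentially. Writing $p_t-1$ as the convolution of $p_{1/3}$, $p_{t-2/3}-1$ and $p_{1/3}$, we see that all derivatives decay exponentially too. This gives the bounds for $t\ge1$. The derivatives in $y$ are covered because the adjoint $\frac12\Delta-W$ is an operator of the same kind.
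\end{example}

\begin{example}[Lie groups]\label{ex.grp}
Let $M$ be a connected Lie group of polynomial volume growth with Haar measure $m$. Let $V_1,\dots,V_d$ be left-invariant and let $V_0=0$, so that $W=0$. Then (D), (G), (R$_1$) and (P) hold; see \cite{sc90,sc95} and \cite[Chapter VIII]{vsc}. If $M$ is nilpotent, (R$_k$) holds for every $k$ by \cite[Chapter IV]{vsc}.
\end{example}

\begin{example}[Divergence form operators]\label{ex.div}
Let $M=\R^e$ with Lebesgue measure, and let $W=0$. Then (D) and (G) hold if the $V_i$ are of class $C_b^\infty$ and are bracket generating uniformly in space \cite{ks3,ks88}. They also hold if $\Delta$ is uniformly elliptic, and then $A$ depends only on $e$ and the ellipticity constant \cite{aro}.
\end{example}

\section{Preliminaries from nilpotent approximation}\label{s.nil}

Lemma \ref{le.mom} below is needed throughout the paper. The rest of this section is used only to obtain the best constants.

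We first recall the lifting theorem in the form that we need.

\begin{proposition}\label{pr.lift}
Let $x_k\in M$ and $r_k>0$. Suppose either that $M$ is a nilpotent group as in Example \ref{ex.grp}, or that $M$ is compact, $x_k$ converges and $r_k\to0$. Then there is a free nilpotent Lie group $\F$, with left-invariant generators $Y_1,\dots,Y_d$, for which the following holds. There are smooth maps $\Xi_k$ into $M$ and smooth vector fields $Y_1^k,\dots,Y_d^k$, defined on any given compact subset of $\F$ once $k$ is large, such that:
\begin{enumerate}
\item[{\rm (1)}] $\Xi_k(1)=x_k$, and $Y_i^k(f\circ\Xi_k)=r_k(V_if)\circ\Xi_k$ for smooth $f$;
\item[{\rm (2)}] $Y_i^k\to Y_i$ locally uniformly, together with all derivatives;
\item[{\rm (3)}] $\rho(x_k,\Xi_k(g))=O(r_k)$ locally uniformly in $g$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\delta_r$ be the dilations of $\F$. In the group case take the homomorphism $\pi\colon\F\to M$ that sends $Y_i$ to $V_i$, and put $\Xi_k(g)=x_k\pi(\delta_{r_k}g)$ and $Y^k_i=Y_i$.

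In the compact case, lift the $V_i$ near $\lim x_k$ to vector fields that are free up to the step of the system \cite[Theorem 4]{rs}. In exponential coordinates centred at $(x_k,0)$, the lifted fields differ from the $Y_i$ by fields of local degree at most zero, which depend smoothly on the centre \cite[Theorem 5]{rs}. Let $\Xi_k$ be the composition of $\delta_{r_k}$, the exponential chart and the projection to $M$. Let $Y_i^k$ be the pullback of $r_k$ times the lift of $V_i$. Then (1) and (2) hold. Property (3) is the comparison between exponential balls and metric balls in \cite{nsw}.
\end{proof}

The next lemma is a finite step of the proof of Hausdorff's moment theorem.

\begin{lemma}\label{le.mom}
Let $K>0$ and $N\ge2$. Let $\ell$ be a linear functional on the real polynomials in $\zeta$ of degree at most $N$. Assume that $\ell(\zeta^j(K-\zeta)^{N-j})\ge0$ for $0\le j\le N$. Then the numbers $a_i=\ell(\zeta^i)$ satisfy
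\[
a_1^2\le a_0a_2+\frac KN\,a_0a_1 .
\]
\end{lemma}

\begin{proof}
Put $b_j=\binom NjK^{-N}\ell(\zeta^j(K-\zeta)^{N-j})\ge0$. The binomial theorem gives
\[
\sum_jb_j=a_0,\qquad\sum_jjb_j=\frac NKa_1,\qquad\sum_jj(j-1)b_j=\frac{N(N-1)}{K^2}a_2 .
\]
In particular $a_0,a_1,a_2\ge0$. Now apply $(\sum jb_j)^2\le(\sum b_j)(\sum j^2b_j)$.
\end{proof}

The following consequence is a form of Margulis' theorem \cite{mar}; see also \cite{kpp}. We include the short proof.

\begin{lemma}\label{le.liou}
Let $G$ be a Carnot group and let $Y_1,\dots,Y_d$ be a basis of its first layer. Let $U>0$ solve $\partial_sU=\frac12\sum_iY_i^2U$ on $\R\times G$, and assume that the functions $Y_i\log U$ are bounded. Then $Y_\xi^2\log U\ge0$ for all $\xi\in\R^d$, and
\[
\frac12\sum_i(Y_i\log U)^2\le\partial_s\log U .
\]
\end{lemma}

\begin{proof}
Let $z\in G$ be central and let $h>0$. The operator $Su(s,g)=u(s-h,gz)$ preserves the cone of non-negative solutions on $\R\times G$. By Bony's Harnack inequality \cite[Chapter III]{vsc} and left invariance, there is a constant $K$ such that $Su\le Ku$ for every $u$ in this cone. Hence $K-S$ preserves the cone as well.

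Apply Lemma \ref{le.mom} to $\ell(Q)=(Q(S)U)(s,g)$. Letting $N\to\infty$ and then $h\to0$, we get
\begin{equation}\label{cvxz}
U(s,gz)^2\le U(s,g)\,U(s,gz^2).
\end{equation}
Thus $j\mapsto\log U(s,gz^j)$ is convex on $\mathbb Z$.

Suppose that $G$ has step $n\ge2$ and that $z$ lies in the top layer. The distance from $g$ to $gz^j$ is $O(|j|^{1/n})$. So this convex function is $O(1+|j|^{1/n})$, and therefore it is constant. Hence $U$ descends to the quotient of $G$ by its top layer.

By induction we may assume $G=\R^d$. Then \eqref{cvxz} says that $\log U(s,\cdot)$ is convex, which is the first claim. The second follows from $2\partial_s\log U=\sum_i\{Y_i^2\log U+(Y_i\log U)^2\}$.
\end{proof}

\section{Time regularity of the heat kernel}\label{s.time}

In this section only (D) and (G) are assumed, and the constants depend only on $A$.

We call a pair $(\kappa,\gamma)\in(0,\infty)\times\R$ \emph{admissible with constant $K$} if
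\begin{equation}\label{adm}
e^{\gamma\rho(z,z')^2/\tau}\,p_\tau(z,z')\le e^K\,p_{\kappa\tau}(z,z')\qquad\text{for all }\tau>0,\ z,z'\in M .
\end{equation}
The Gaussian bounds supply two kinds of admissible pairs.
\begin{itemize}
\item By \eqref{dom} with $L=2A$, the pair $(\kappa_0,\gamma_0):=(2A^2,1/(2A))$ is admissible with some constant $K_0$.
\item By (G), each pair $(\kappa,-2A)$ with $\frac12\le\kappa\le1$ is admissible with constant $2\log A$.
\end{itemize}

Fix $t>0$, $x,y\in M$ and $n\in\N$, and put $\tau=t/n$. Under the pinned measure $\Q^t_{x,y}$, the vector $(X_\tau,\dots,X_{(n-1)\tau})$ has density
\begin{equation}\label{fdd}
p_t(x,y)^{-1}\prod_{j=1}^np_\tau(z_{j-1},z_j),\qquad z_0=x,\quad z_n=y .
\end{equation}
With $\E$ denoting the expectation for this measure, we set
\[
\theta_j=\frac{\rho(X_{(j-1)\tau},X_{j\tau})^2}{\tau},\qquad\Theta=\frac1n\sum_{j=1}^n\E[\theta_j].
\]

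\begin{lemma}\label{le.surg}
If $(\kappa,\gamma)$ is admissible with constant $K$, then
\begin{align}
\gamma\Theta&\le K+\log\frac{p_{t+(\kappa-1)\tau}(x,y)}{p_t(x,y)},\label{one}\\
\gamma\Theta&\le K+\frac1n\log\frac{p_{\kappa t}(x,y)}{p_t(x,y)}.\label{all}
\end{align}
Furthermore,
\begin{equation}\label{theta}
\frac{\rho(x,y)^2}{nt}\le\Theta\le C\Bigl(1+\frac{\rho(x,y)^2}{nt}\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{adm} first to the $j$th factor in \eqref{fdd}, and then to all $n$ factors. By the Chapman-Kolmogorov equation,
\begin{equation}\label{expmom}
\E[e^{\gamma\theta_j}]\le e^K\,\frac{p_{t+(\kappa-1)\tau}}{p_t},\qquad
\E\bigl[e^{\gamma(\theta_1+\dots+\theta_n)}\bigr]\le e^{nK}\,\frac{p_{\kappa t}}{p_t}.
\end{equation}
The choice $(\kappa_0,\gamma_0)$ shows that $\Theta<\infty$. Jensen's inequality, followed in the first case by averaging over $j$, gives \eqref{one} and \eqref{all}.

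By the triangle and Cauchy-Schwarz inequalities, $\sum_j\theta_j\ge\rho^2/(n\tau)=\rho^2/t$. This is the lower bound in \eqref{theta}. For the upper bound, use \eqref{all} with $(\kappa_0,\gamma_0)$, together with the estimate $p_{\kappa_0t}/p_t\le A^2e^{A\rho^2/t}$ from (G).
\end{proof}

\begin{proposition}\label{pr.back}
For all $t,h>0$ and $x,y,y'\in M$ we have:
\begin{enumerate}
\item[{\rm (1)}] $p_{t+h}(x,y)\le C\exp(Ch\rho^2/t^2)\,p_t(x,y)$;
\item[{\rm (2)}] $|\partial_t^jp_t(x,y)|\le C\omega^{2j}p_t(x,y)$ for $j=1,2$;
\item[{\rm (3)}] $p_t(x,y')\le Cp_t(x,y)$ whenever $\rho(y,y')\le1/\omega_t(x,y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $h>t$, (1) follows at once from (G). Let $h\le t$. We use Lemma \ref{le.surg} at time $t'=t+h$ with
\[
n=\Bigl\lfloor\frac{t'}{2h}\Bigr\rfloor\ge\frac{t'}{4h},\qquad\tau=\frac{t'}n\ge2h,\qquad\kappa=1-\frac h\tau\in\Bigl[\frac12,1\Bigr),\qquad\gamma=-2A .
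\]
Then $t'+(\kappa-1)\tau=t$. So \eqref{one} and \eqref{theta} give
\[
\log\frac{p_{t+h}}{p_t}\le2\log A+2A\Theta\le C\Bigl(1+\frac{h\rho^2}{t^2}\Bigr),
\]
which is (1).

For (2) and (3) put $\sigma=\omega^{-2}/2$. Then $\sigma\le t/2$ and $\sigma\rho^2/t^2\le1$. Thus (1) gives $p_{t+(\kappa_0-1)\sigma}(x,y)\le Cp_t(x,y)$.

By (G) and \eqref{dom}, $|\partial_\sigma^jp_\sigma|\le C\sigma^{-j}p_{\kappa_0\sigma}$ on $M\times M$. Hence
\[
|\partial_t^jp_t(x,y)|=\Bigl|\int(\partial^j_\sigma p_\sigma)(x,z)\,p_{t-\sigma}(z,y)\,m(dz)\Bigr|\le C\sigma^{-j}p_{t+(\kappa_0-1)\sigma}(x,y),
\]
and (2) follows.

In the situation of (3) we have $\rho(z,y)^2\le2\rho(z,y')^2+4\sigma$ for all $z$. So (G) and \eqref{dom} give $p_\sigma(z,y')\le Cp_{\kappa_0\sigma}(z,y)$. Integrating against $p_{t-\sigma}(x,z)\,m(dz)$ proves (3).
\end{proof}

Inequality \eqref{one} with $(\kappa_0,\gamma_0)$ shows that $p_t$ grows over time intervals that are long compared with $t^2/\rho^2$. To bound the derivative itself from below, we show that $\log p_t$ is asymptotically convex on this time scale.

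\begin{lemma}\label{le.cvx}
Let $t_k>0$ and $x_k,y_k\in M$. Put $\rho_k=\rho(x_k,y_k)$ and assume $\rho_k^2/t_k\to\infty$. Set $r_k=t_k/\rho_k$ and
\[
\psi_k(s)=\log\frac{p_{t_k+sr_k^2}(x_k,y_k)}{p_{t_k}(x_k,y_k)} .
\]
Then a subsequence of $(\psi_k)$ converges in $C^1_{\rm loc}(\R)$. Every such limit $\psi$ is convex and has the following properties.
\begin{enumerate}
\item[{\rm (1)}] If $(\kappa,\gamma)$ is admissible, $\kappa>1$ and $\gamma>0$, then $\psi'(0)\ge\gamma/(\kappa-1)$.
\item[{\rm (2)}] Suppose that there are constants $C_1$ and $\lambda$ such that $\Theta\le C_1+\lambda\rho^2/(nt)$ for all $t,x,y,n$. If $(\kappa,\gamma)$ is admissible, $\kappa<1$ and $\gamma<0$, then $\psi'(0)\le\lambda|\gamma|/(1-\kappa)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $r_k^2/t_k\to0$, we have $r_k\,\omega_{t_k+sr_k^2}(x_k,y_k)\to1$ locally uniformly in $s$. By Proposition \ref{pr.back} (2), $\psi_k'$ and $\psi_k''$ are locally uniformly bounded. As $\psi_k(0)=0$, this gives the compactness.

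We next prove convexity. For $t_0\ge0$ let $\cP(t_0)$ be the cone of functions $u\colon(t_0,\infty)\times M\to[0,\infty)$ such that $u(t+s,\cdot)=P_su(t,\cdot)$ for all $t>t_0$ and $s>0$. The function $(t,x)\mapsto p_t(x,y)$ belongs to $\cP(0)$.

Fix $h>0$. Put $Su(t,\cdot)=u(t-h,\cdot)$, $\tau=h/(\kappa_0-1)\le h$ and $K_1=e^{K_0}$. If $u\in\cP(t_0)$ and $t>t_0+2h$, then \eqref{adm} gives
\[
Su(t,\cdot)=P_\tau u(t-h-\tau,\cdot)\le K_1P_{\kappa_0\tau}u(t-h-\tau,\cdot)=K_1u(t,\cdot).
\]
So both $S$ and $K_1-S$ map $\cP(t_0)$ into $\cP(t_0+2h)$. Therefore Lemma \ref{le.mom} applies to $\ell(Q)=(Q(S)p_\cdot(\cdot,y))(t,x)$ whenever $t>2Nh$. It yields
\[
p_{t-h}^2\le p_t\,p_{t-2h}+\frac{K_1}N\,p_t\,p_{t-h}.
\]
Take $(x,y)=(x_k,y_k)$, $t=t_k+sr_k^2$ and $h=\sigma r_k^2$, where $s\in\R$ and $\sigma>0$. For fixed $N$ the condition $t>2Nh$ holds when $k$ is large. Divide by $p_{t_k}^2$, let $k\to\infty$, and then let $N\to\infty$. We obtain $2\psi(s-\sigma)\le\psi(s)+\psi(s-2\sigma)$. Hence $\psi$ is convex, and in particular $\psi(s)\ge s\psi'(0)$.

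Finally let $(\kappa,\gamma)$ be admissible with constant $K$, and fix $\sigma>0$. Use \eqref{one} with
\[
t=t_k-(\kappa-1)\sigma r_k^2,\qquad n=\bigl\lfloor t_k/(\sigma r_k^2)\bigr\rfloor,
\]
and write $\Theta_k$ for the corresponding value of $\Theta$. As $k\to\infty$ we have $\tau/r_k^2\to\sigma$ and $\rho_k^2/(nt)\to\sigma$. Therefore
\[
\limsup_{k\to\infty}\gamma\Theta_k\le K-\psi(-(\kappa-1)\sigma)\le K+(\kappa-1)\sigma\psi'(0).
\]
In case (1) the left side is at least $\gamma\sigma$, by \eqref{theta}. In case (2) it is at least $\gamma(C_1+\lambda\sigma)$. Dividing by $\sigma$ and letting $\sigma\to\infty$ proves both claims.
\end{proof}

We can now prove the result on which the later sections rest.

\begin{theorem}\label{th.time}
Assume {\rm (D)} and {\rm (G)}. There are constants $c,C>0$, depending only on $A$, such that for all $t>0$ and $x,y\in M$
\begin{equation}\label{time}
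c\,\omega_t(x,y)^2-\frac Ct\le\partial_t\log p_t(x,y)\le C\,\omega_t(x,y)^2 .
\end{equation}
\end{theorem}

\begin{proof}
Proposition \ref{pr.back} (2) gives the upper bound. For each fixed $R$ it also gives the lower bound in the region $\rho\le R\sqrt t$, with $C$ depending on $R$.

Put $c_0=\gamma_0/(\kappa_0-1)$. It remains to find $R$ such that $\partial_t\log p_t\ge c_0\rho^2/(2t^2)$ when $\rho\ge R\sqrt t$. If there were no such $R$, we would obtain a sequence as in Lemma \ref{le.cvx} with $\psi_k'(0)<c_0/2$. This contradicts part (1) of that lemma.

The proof of the lemma is unchanged if the manifold and the operator vary with $k$ while $A$ stays fixed. Hence $R$ depends only on $A$.
\end{proof}

\section{Logarithmic derivative estimates}\label{s.log}

Recall that (D) and (G) are standing assumptions.

\begin{theorem}\label{th.log}
Assume {\rm (R$_k$)}. If $|I|\le k$, $|J|\le k$ and $|I|+|J|\ge1$, then for all $t>0$ and $x,y\in M$
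\[
\frac{|V_I^xV_J^yp_t(x,y)|}{p_t(x,y)}+|V_I^xV_J^y\log p_t(x,y)|\le C\Bigl(\frac{\rho(x,y)}t+\frac1{\sqrt t}\Bigr)^{|I|+|J|}.
\]
In particular, this holds to all orders on compact manifolds and on nilpotent groups.
\end{theorem}

\begin{proof}
By (G), (R$_k$) and \eqref{dom}, there is $\kappa\ge2$ such that
\[
|V^x_Ip_\sigma|\le C\sigma^{-|I|/2}p_{\kappa\sigma},\qquad|V^y_Jp_\sigma|\le C\sigma^{-|J|/2}p_{\kappa\sigma}
\]
on $M\times M$ for all $\sigma>0$. Take $\sigma=\omega^{-2}/3\le t/3$, and write $p_t$ as the convolution of $p_\sigma$, $p_{t-2\sigma}$ and $p_\sigma$. The derivatives fall on the two outer factors. Therefore
\[
|V_I^xV_J^yp_t(x,y)|\le C\sigma^{-(|I|+|J|)/2}p_{t+2(\kappa-1)\sigma}(x,y)\le C\omega^{|I|+|J|}p_t(x,y),
\]
where the last step is Proposition \ref{pr.back} (1). The derivative of $\log p_t$ is a sum of products of quotients $V^x_{I'}V^y_{J'}p_t/p_t$, and in each product the orders add up to $|I|+|J|$.
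\end{proof}

On $[0,T)$ the pinned process under $\Q^T_{a,b}$ is a Doob transform of $X$. It solves \eqref{sde} with $dw_s$ replaced by $dw_s+\beta_s\,ds$, where $\beta_s=(\nabla\log p_{T-s}(\cdot,b))(X_s)$. The next result says that its increments and its drift obey the same bounds as those of a Euclidean Brownian bridge.

\begin{corollary}\label{co.pin}
Assume {\rm (R$_1$)}. For all $T>0$, $a,b\in M$, $0\le s<s'\le T$ and $q\ge1$, we have under $\Q^T_{a,b}$
\[
\|\rho(X_s,X_{s'})\|_{L^q}\le C\Bigl(\frac{s'-s}T\rho(a,b)+\sqrt{q(s'-s)}\Bigr),\qquad
\|\beta_s\|_{L^q}\le C\Bigl(\frac{\rho(a,b)}T+\sqrt{\frac q{T-s}}\Bigr).
\]
\end{corollary}

\begin{proof}
Put $h=s'-s$. Arguing as for \eqref{expmom} and then using Proposition \ref{pr.back} (1), we get
\[
\E\bigl[e^{\gamma_0\rho(X_s,X_{s'})^2/h}\bigr]\le e^{K_0}\frac{p_{T+(\kappa_0-1)h}(a,b)}{p_T(a,b)}\le Ce^{Ch\rho(a,b)^2/T^2}.
\]
So the positive part of $\rho(X_s,X_{s'})^2/h-C'h\rho(a,b)^2/T^2$ has a uniform exponential tail for a suitable $C'$. This gives the first bound. The second follows from the case $s'=T$, since $|\beta_s|\le C\omega_{T-s}(X_s,b)$ by Theorem \ref{th.log}.
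\end{proof}

We turn to the Li-Yau inequality. The second estimate in part (2) below is an analogue of Hamilton's matrix inequality \cite{ham}.

\begin{theorem}\label{th.ly}
Let $u(t,\cdot)=P_tf$, where $f\ge0$ is bounded, measurable and not almost everywhere zero.
\begin{enumerate}
\item[{\rm (1)}] Assume {\rm (R$_1$)}. There are constants $\alpha$ and $C$ such that, on $(0,\infty)\times M$,
\[
\frac12|\nabla\log u|^2\le\alpha\,\partial_t\log u+\frac Ct .
\]
\item[{\rm (2)}] Let $M$ be a compact manifold as in Example \ref{ex.cpt} or a nilpotent group as in Example \ref{ex.grp}. For every $\eta>0$ there is $C_\eta$ such that, for all unit vectors $\xi\in\R^d$,
\[
\frac12|\nabla\log u|^2\le(1+\eta)\,\partial_t\log u+\frac{C_\eta}t,\qquad
-V_\xi^2\log u\le\eta\,\partial_t\log u+\frac{C_\eta}t .
\]
\end{enumerate}
The same inequalities hold for $u(t,\cdot)=p_t(\cdot,y)$.
\end{theorem}

\begin{proof}
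Multiply each inequality by $u$. The right side becomes linear in $u$. The left side becomes $|\nabla u|^2/(2u)$ or $(V_\xi u)^2/u-V_\xi^2u$, and both are subadditive in $u$ by the Cauchy-Schwarz inequality. So it suffices to treat $u(t,\cdot)=p_t(\cdot,y)$, uniformly in $y$.

Part (1) now follows from $|\nabla\log u|^2\le C\omega^2$ and the lower bound in \eqref{time}.

Suppose that one of the two inequalities in (2) fails for some $\eta$. Then there are $t_k,x_k,y_k$, and unit vectors $\xi_k$ in the second case, at which it fails with $C_\eta=k$. By Theorems \ref{th.time} and \ref{th.log}, each logarithmic term in the inequality is $O(\omega^2)$. Hence $\rho_k^2/t_k\to\infty$, where $\rho_k=\rho(x_k,y_k)$.

Put $r_k=t_k/\rho_k$, so that $r_k/\rho_k\to0$ and $r_k^2/t_k\to0$. If $M$ is compact, then $r_k\to0$ and we may assume that $x_k$ converges. We may also assume $\xi_k\to\xi$. With the maps of Proposition \ref{pr.lift}, define
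\[
U_k(s,g)=\frac{p_{t_k+sr_k^2}(\Xi_k(g),y_k)}{p_{t_k}(x_k,y_k)},\qquad(s,g)\in\R\times\F .
\]
Then $U_k(0,1)=1$ and
\begin{equation}\label{eqk}
\partial_sU_k=\frac12\sum_i(Y_i^k)^2U_k+r_k\sum_i(c_i\circ\Xi_k)\,Y_i^kU_k .
\end{equation}
In the group case the last sum vanishes. In the compact case its coefficients tend to zero with all derivatives.

By Proposition \ref{pr.lift} (3), $r_k\,\omega_{t_k+sr_k^2}(\Xi_k(g),y_k)\to1$ locally uniformly in $(s,g)$. So on each compact set, Theorems \ref{th.time} and \ref{th.log} give for large $k$
\[
|\partial_s\log U_k|\le C,\qquad|Y_I^k\log U_k|\le C_I\quad(|I|\ge1).
\]
The constants do not depend on the compact set.

By Proposition \ref{pr.lift} (2), on a compact set every coordinate vector field of $\F$ is a combination of brackets of the $Y_i^k$, with coefficients bounded in $C^\infty$ uniformly in large $k$. Hence $\log U_k$ and all its spatial derivatives are locally uniformly bounded. By \eqref{eqk}, so are their time derivatives.

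Along a subsequence, therefore, $U_k$ converges locally uniformly to a function $U>0$, and so do $\partial_sU_k$ and all spatial derivatives. The limit satisfies the hypotheses of Lemma \ref{le.liou}. Moreover $\partial_s\log U(0,1)>0$, by the lower bound in \eqref{time}.

Multiply the failing inequality by $r_k^2$ and let $k\to\infty$. At the point $(0,1)$ we obtain
\[
\frac12\sum_i(Y_i\log U)^2\ge(1+\eta)\,\partial_s\log U\qquad\text{or}\qquad-Y_\xi^2\log U\ge\eta\,\partial_s\log U .
\]
Either statement contradicts Lemma \ref{le.liou}.
\end{proof}

For symmetric generators we can identify the leading constants. They are the same as in Euclidean space.

\begin{theorem}\label{th.sharp}
Let $M$ be as in Theorem \ref{th.ly} {\rm (2)}, and assume $W=0$. For every $\eta>0$ there is $C_\eta$ such that, for all $t>0$ and $x,y\in M$,
\[
\Bigl|\partial_t\log p_t(x,y)-\frac{\rho^2}{2t^2}\Bigr|\le\eta\frac{\rho^2}{t^2}+\frac{C_\eta}t,\qquad
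|\nabla\log p_t(\cdot,y)|(x)\le(1+\eta)\frac\rho t+\frac{C_\eta}{\sqrt t}.
\]
\end{theorem}

\begin{proof}
Let $0<\delta<1$. As in \cite{ly}, we integrate the first inequality of Theorem \ref{th.ly} (2) for $p_\cdot(\cdot,y)$ along a geodesic from $y$ to $x$, traversed at constant speed during $[\delta t,t]$. This gives
\[
p_t(x,y)\ge c_\delta\,p_{\delta t}(y,y)\exp\Bigl(-\frac{(1+\delta)\rho^2}{2(1-\delta)t}\Bigr).
\]
By (G) and the symmetry of $p_t$, it follows that for every $\eta>0$
\[
p_t(x,y)\ge c_\eta\,v(x,\sqrt t)^{-1}e^{-(1+\eta)\rho^2/(2t)} .
\]
Combining this with \eqref{sharpup} and (D) has two consequences. First, $(\kappa,\gamma)$ is admissible whenever $\gamma<\frac12(1-1/\kappa)$. Second, $p_{2t}/p_t\le C_\eta\exp((\frac14+\eta)\rho^2/t)$ for every $\eta>0$.

Use \eqref{all} with $\kappa=2$ and $\gamma$ close to $\frac14$. We find that for every $\lambda>1$ there is $C_\lambda$ with $\Theta\le C_\lambda+\lambda\rho^2/(nt)$.

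Let $\psi$ be any limit in Lemma \ref{le.cvx}. Part (1) of that lemma gives $\psi'(0)\ge1/(2\kappa)$ for every $\kappa>1$. Part (2) gives $\psi'(0)\le\lambda/(2\kappa)$ for every $\kappa<1$ and $\lambda>1$. Hence $\psi'(0)=\frac12$. This means that $(t^2/\rho^2)\,\partial_t\log p_t\to\frac12$ uniformly as $\rho^2/t\to\infty$.

Where $\rho^2/t$ is bounded we have $|\partial_t\log p_t|\le C/t$. This proves the first estimate. The second follows from the first and Theorem \ref{th.ly} (2).
\end{proof}

\section{Gradient bound and logarithmic Sobolev inequality}\label{s.fun}

Throughout this section we fix $x\in M$ and $t>0$. We write $p=p_t(x,\cdot)$, $\omega=\omega_t(x,\cdot)$ and $d\mu=p\,dm$. Note that $t\omega^2\ge1$, and that $1/\omega$ is $1$-Lipschitz with $|\nabla(1/\omega)|\le1/(t\omega^2)$.

\begin{theorem}\label{th.be}
Assume {\rm (R$_1$)} and {\rm (P)}. There is a constant $C_*$ such that, for all $f\in\cD$, $t>0$ and $x\in M$,
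\[
|\nabla P_tf|(x)\le C_*\,P_t(|\nabla f|)(x),\qquad\Ent_\mu(f^2)\le2C_*^2\,t\int|\nabla f|^2d\mu .
\]
In particular, this holds on every compact manifold and on every Lie group of polynomial growth, in the settings of Examples \ref{ex.cpt} and \ref{ex.grp}.
\end{theorem}

\begin{proof}
We first show that there is $R\ge2$ with the following property. If $B=B(x,R\sqrt t)$, then every bounded Lipschitz function $g\ge0$ satisfies
\begin{equation}\label{ub}
\int g\,\omega\,d\mu\le C\int|\nabla g|\,d\mu+\frac C{\sqrt t}\int_Bg\,d\mu .
\end{equation}

If $M$ is compact and $\sqrt t\ge\operatorname{diam}M$, then $B=M$ and $\omega\le2/\sqrt t$, so there is nothing to prove. In all other cases either $W=0$, or $M$ is compact and $\omega\ge1/\operatorname{diam}M$. Hence $|W\phi|\le C\omega|\nabla\phi|$.

Suppose first that $g$ has compact support, and put $\phi=g/\omega$ in \eqref{weak}. On the left we use the lower bound in \eqref{time}. On the right we use $|\nabla p|\le C\omega p$, from Theorem \ref{th.log}. This gives
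\[
\int\Bigl(c\,\omega^2-\frac Ct\Bigr)\frac g\omega\,d\mu\le C\int\omega\,|\nabla\phi|\,d\mu\le C\int|\nabla g|\,d\mu+C\int\frac g{t\omega}\,d\mu .
\]
Consequently
\[
\int g\,\omega\,d\mu\le C\int|\nabla g|\,d\mu+C\int\frac g{t\omega}\,d\mu .
\]
Outside $B$ we have $1/(t\omega)\le\omega/R^2$. So for large $R$ this part of the last integral is absorbed by the left side. On $B$ we have $1/(t\omega)\le1/\sqrt t$. This proves \eqref{ub} for compactly supported $g$. For general $g$, apply it to $g\,(1-\rho(x,\cdot)/n)_+$ and let $n\to\infty$.

Now let $f\in\cD$ and $g=|f-f_B|$. On $B(x,AR\sqrt t)$ the density $p$ is comparable to the constant $1/v(x,\sqrt t)$, by (G). Hence (P) bounds the last term of \eqref{ub} by $C\int|\nabla f|\,d\mu$. Since $P_t1=1$, Theorem \ref{th.log} and \eqref{ub} give
\[
|\nabla P_tf|(x)=\Bigl|\int(f(y)-f_B)\,\nabla^xp_t(x,y)\,m(dy)\Bigr|\le C\int g\,\omega\,d\mu\le C_*\int|\nabla f|\,d\mu .
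\]

The logarithmic Sobolev inequality follows by the standard semigroup argument. Let $F=f^2+\varepsilon$ with $\varepsilon>0$, and start $X$ at $x$. Apply It\^o's formula to $N_s\log N_s$, where $N_s=P_{t-s}F(X_s)$ is a bounded martingale. We obtain
\[
\Ent_\mu(F)=\frac12\int_0^tP_s\Bigl(\frac{|\nabla P_{t-s}F|^2}{P_{t-s}F}\Bigr)(x)\,ds\le\frac{C_*^2\,t}2\int\frac{|\nabla F|^2}F\,d\mu .
\]
Here we used the gradient bound and $(P_\sigma|\nabla F|)^2\le P_\sigma F\cdot P_\sigma(|\nabla F|^2/F)$. Since $|\nabla F|^2/F\le4|\nabla f|^2$, letting $\varepsilon\to0$ completes the proof.
\end{proof}

For the logarithmic Sobolev inequality, no bound on $\nabla p_t$ is needed in the symmetric case.

\begin{theorem}\label{th.lsi}
Assume $W=0$, {\rm (D)} and {\rm (G)}. There is a constant $C$, depending only on $A$, such that for all $f\in\cD$, $t>0$ and $x\in M$
\[
\Ent_\mu(f^2)\le Ct\int|\nabla f|^2d\mu .
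\]
\end{theorem}

\begin{proof}
Set $\cE(f)=\int|\nabla f|^2d\mu$ and $\Omega(f)=\int f^2\omega^2d\mu$.

Since $1/\omega$ is $1$-Lipschitz and $m$ is doubling, the Whitney construction gives balls $B_j=B(y_j,r_j)$, $r_j=1/(10\,\omega(y_j))$, with bounded overlap. It also gives Lipschitz functions $\chi_j$ supported in $B_j$ such that $\sum_j\chi_j^2=1$ and $|\nabla\chi_j|\le C/r_j$. On $B_j$ the function $\omega$ is comparable to $1/r_j$. By Proposition \ref{pr.back} (3), $p$ is comparable to $p(y_j)$ there.

Until the last paragraph of the proof, $f$ is Lipschitz with compact support.

We first bound $\nabla\log p$ in an integrated sense. For a compactly supported Lipschitz function $g$, integration by parts gives
\[
\int g^2\frac{\Delta p}p\,dm=\int\bigl(g^2|\nabla\log p|^2-2g\nabla g\cdot\nabla\log p\bigr)dm
\ge\int\Bigl(\frac12g^2|\nabla\log p|^2-2|\nabla g|^2\Bigr)dm .
\]
By \eqref{time}, $\Delta p/p=2\partial_t\log p\le C\omega^2$. Take $g=f\chi_j$, multiply by $p(y_j)$ and sum over $j$. This yields
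\[
\int f^2|\nabla\log p|^2d\mu\le C\,(\cE(f)+\Omega(f)).
\]
Now use \eqref{weak} with $\phi=f^2$, together with the lower bound in \eqref{time}:
\[
c\,\Omega(f)-\frac Ct\int f^2d\mu\le-\int f\,\nabla f\cdot\nabla\log p\,d\mu\le C\,\cE(f)^{1/2}\bigl(\cE(f)+\Omega(f)\bigr)^{1/2}.
\]
Hence $\Omega(f)\le C\cE(f)+Ct^{-1}\int f^2d\mu$. Outside $B=B(x,R\sqrt t)$ we have $1/t\le\omega^2/R^2$. So for a large constant $R$,
\begin{equation}\label{ub2}
\Omega(f)\le C\,\cE(f)+\frac Ct\int_Bf^2d\mu .
\end{equation}

We next bound the entropy. Normalize $\int f^2d\mu=1$ and put $g_j=f\chi_j$. Since $p$ is comparable to a constant on $B_j$, the inequality \eqref{sob} holds on $B_j$ with $\mu$ in place of $m$.

For any probability measure, Jensen's inequality gives
\[
\Ent(g^2)\le\frac q{q-2}\|g\|_2^2\log\frac{\|g\|_q^2}{\|g\|_2^2}\le\frac q{q-2}\|g\|_q^2 .
\]
We apply this to $g_j$ and the normalized restriction of $\mu$ to $B_j$. Since $\int g_j^2d\mu\le1$, we find
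\begin{equation}\label{loc}
\int g_j^2\log g_j^2\,d\mu\le C\int(r_j^2|\nabla g_j|^2+g_j^2)\,d\mu+\log\frac1{\mu(B_j)}\int g_j^2\,d\mu .
\end{equation}

The ball $B(x,\sqrt t)$ is contained in $B(y_j,t\omega(y_j))$. So (D) gives $v(x,\sqrt t)\le C(t\omega(y_j)^2)^Cm(B_j)$. With the lower bound in (G), this shows that $\log(1/\mu(B_j))\le Ct\omega(y_j)^2$.

We also have $r_j^2\le t$. By bounded overlap, $\sum_j\chi_j^2\log\chi_j^2\ge-C$. Summing \eqref{loc} over $j$, we therefore obtain
\begin{equation}\label{def}
\Ent_\mu(f^2)\le Ct\,(\cE(f)+\Omega(f)).
\end{equation}
By homogeneity the normalization can now be dropped.

The cutoff used in the previous proof extends \eqref{ub2} and \eqref{def} to bounded Lipschitz functions. Let $f\in\cD$ and put $g=f-f_B$. The density $p$ is comparable to a constant on $B(x,2R\sqrt t)$. So \eqref{ub2} and \eqref{poin} give $\Omega(g)\le C\cE(f)$. Rothaus' lemma \cite[Lemma 5.1.4]{bgl} states that $\Ent_\mu((g+k)^2)\le\Ent_\mu(g^2)+2\int g^2d\mu$ for every constant $k$. Using \eqref{def} and $\int g^2d\mu\le t\,\Omega(g)$, we conclude that $\Ent_\mu(f^2)\le Ct\,\cE(f)$.
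\end{proof}

\begin{example}
Theorem \ref{th.lsi} applies for all times to the operators of Example \ref{ex.div}. For a uniformly elliptic operator in divergence form on $\R^e$, the constant depends only on $e$ and the ellipticity constant. It does not depend on the derivatives of the coefficients.
\end{example}

\begin{remark}
Condition (R$_1$) cannot be removed from Theorem \ref{th.ly} (1). Indeed, the Li-Yau inequality for $p_t(\cdot,y)$ gives $|\nabla^xp_t|^2\le2p_t(\alpha\,\partial_tp_t+Cp_t/t)$. By (G), this is a Gaussian bound for $\nabla^xp_t$. So when $W=0$ and (D) and (G) hold, the Li-Yau inequality with some constants is equivalent to (R$_1$).
\end{remark}

The one restriction we have placed on the equation, beyond the bracket condition, is that $V_0$ be a combination of $V_1,\dots,V_d$. The support theorem of \cite{ina} allows an arbitrary drift. In that generality the Gaussian lower bound may fail and the kernel may vanish \cite{bal}, and our method does not apply. With this restriction, singular controls have no effect on any of the estimates \eqref{i.log}--\eqref{i.lsi}.

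\end{document}
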